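\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\sam}{\mathsf{sam}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\eps}{\varepsilon}
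\newcommand{\eac}{\varepsilon_{\mathrm{ac}}}

\title{Testing Satisfiability of Constraint Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify all finite-domain constraint satisfaction problems (CSPs) by the number of independent samples, drawn from an unknown distribution over constraints, that are needed to test satisfiability. On $n$ variables, the answer is $\Theta(n^{1-1/k})$ for an integer $k$ if arc consistency solves the CSP (outside a discrete set of proximity parameters). It is $\Theta(n/\log n)$ if the basic linear program solves the CSP but arc consistency does not, and $\Theta(n)$ otherwise. For approximating the optimum, the complexity is $\Theta(n/\log n)$ on one side of the integrality gap of the linear program and $\Theta(n)$ on the other. As an application, we determine the sample complexity of every homogeneous graph partition property, solving a problem of Fei on edge distributions.

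Our main tool extends the estimation of the unseen from plain distributions to weighted hypergraphs: any algorithm that explores a constant number of random incident edges can be simulated from $O(n/\log n)$ independent edge samples, whatever the degrees and weights.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

An \emph{edge distribution} is a weighted graph on $n$ vertices that can be inspected only by drawing random edges. Fei \cite{Fei26} introduced the problem of testing whether the support of an edge distribution has a given graph property. In a labeled variant, each sampled pair of vertices is marked as an edge or a non-edge of an unknown graph; this is sample-based distribution-free testing in the sense of \cite{GGR98}.

Two results of \cite{Fei26} show how differently similar properties can behave. Testing $H$-colorability takes $\Theta(n)$ samples, enough to learn a coloring, while testing whether the graph is a clique (plus isolated vertices) takes only $\Theta(n^{2/3})$. That paper ends by asking which properties are much easier to test than to learn, and points to the birthday paradox as the source of the known savings.

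Both properties say that the vertices can be given values from a finite set so that each sampled pair obeys a fixed rule. They are constraint satisfaction problems (CSPs). We answer the question for all such problems, over any finite domain and with constraints of any arity.

\begin{theorem}[Informal]
The sample complexity of testing satisfiability of a distribution over constraints on $n$ variables is $\Theta(n^{1-1/k})$ for an integer $k$ if arc consistency solves the CSP, $\Theta(n/\log n)$ if the basic linear program solves it but arc consistency does not, and $\Theta(n)$ otherwise.
\end{theorem}

Thus, among CSPs, every polynomial saving over learning is due to the birthday paradox. There is exactly one other kind of saving. It is a logarithmic factor, and it requires two-sided error.

\subsection{Distribution-Free Testing of Constraints}

A \emph{template} $\Gamma$ is a finite family of nonempty relations on a finite set $D$. We write $r$ for the largest arity. A \emph{constraint} on a finite variable set $V$ is a pair $(R,x)$, where $R\subseteq D^s$ belongs to $\Gamma$ and $x\in V^s$ has distinct entries. An assignment $\sigma:V\to D$ satisfies it if $\sigma(x)\in R$. An \emph{instance} is a probability distribution $\mu$ over constraints, and
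\[
\dist(\mu):=\min_{\sigma}\ \bP_{c\sim\mu}[\sigma\text{ violates }c].
\]

\begin{definition}
For $0\le a<b<1$, let $\sam_\Gamma(n;a,b)$ be the least $m\ge1$ for which some algorithm, given $m$ independent samples from an arbitrary instance $\mu$ on $[n]$,
\begin{enumerate}[label=(\arabic*)]
\item accepts with probability at least $2/3$ if $\dist(\mu)\le a$;
\item rejects with probability at least $2/3$ if $\dist(\mu)\ge b$.
\end{enumerate}
The case $\sam_\Gamma(n,\eps):=\sam_\Gamma(n;0,\eps)$ is \emph{testing}. A tester has \emph{one-sided error} if it never rejects when $\dist(\mu)=0$.
\end{definition}

The answer is expressed through three standard relaxations of satisfiability. Let $\Delta(D)$ be the set of distributions on $D$. All suprema below range over instances with any number of variables.

\begin{definition}\label{def:relax}
Fix a template $\Gamma$.
\begin{enumerate}[label=(\arabic*)]
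\item For $k\ge1$, let $\eps_k$ be the supremum of $\dist(\mu)$ over instances in which every set of at most $k$ constraints from $\supp(\mu)$ is satisfiable.
\item A set of constraints is \emph{arc-consistent} if there are nonempty sets $D_v\subseteq D$ such that, for each of its constraints $(R,x)$ and each $j$, the $j$-th projection of $R\cap\prod_i D_{x_i}$ is $D_{x_j}$. Let $\eac$ be the supremum of $\dist(\mu)$ over instances with arc-consistent support. We say $\Gamma$ has \emph{width one} if $\eac=0$.
\item For $q\in\Delta(D)^s$, let $g_R(q)$ be the minimum of $\lambda(D^s\setminus R)$ over distributions $\lambda$ on $D^s$ with marginals $q_1,\dots,q_s$. The \emph{basic linear program} (LP) and its \emph{gap curve} are
\[
\lp(\mu):=\min_{p\in\Delta(D)^V}\ \bE_{(R,x)\sim\mu}\,g_R(p_{x_1},\dots,p_{x_s}),\qquad
\psi(a):=\sup\{\dist(\mu):\lp(\mu)\le a\}.
\]
We say that \emph{the LP solves} $\Gamma$ if $\psi(0)=0$.
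\end{enumerate}
\end{definition}

If $\lp(\mu)=0$, the supports of the $p_v$ witness arc consistency. So the LP solves every template of width one.\footnote{Algebraically, width one means having totally symmetric polymorphisms of all arities \cite{FV98,DP99}, and being solved by the LP means having symmetric polymorphisms of all arities \cite{KOTYZ12}.} Asymptotic notation refers to $n\to\infty$, with the template and the proximity parameters fixed.

\begin{theorem}[Classification of testing]\label{thm:main}
Every template $\Gamma$ falls into exactly one of the following cases.
\begin{enumerate}[label=(\arabic*)]
\item $\Gamma$ has width one. Then $\eps_k\to0$, and for $k\geq 2$,
\[
\sam_\Gamma(n,\eps)=\Theta(n^{1-1/k})\qquad\text{whenever }\eps_k<\eps<\eps_{k-1}.
\]
The upper bound is attained with one-sided error.
\item The LP solves $\Gamma$, but $\Gamma$ does not have width one. Then
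\[
\sam_\Gamma(n,\eps)=\Theta(n/\log n)\qquad\text{for all }0<\eps<\eac,
\]
while one-sided error requires $\Theta(n)$ samples.
\item The LP does not solve $\Gamma$. Then $\sam_\Gamma(n,\eps)=\Theta(n)$ for all $0<\eps<\psi(0)$.
\end{enumerate}
\end{theorem}

If the largest minimal unsatisfiable set has $k$ constraints, then $\eps_k=0<\eps_{k-1}$, and the exponent is $1-1/k$ for all small $\eps$. Horn-SAT has width one but arbitrarily large minimal unsatisfiable sets, so its exponent tends to $1$ as $\eps\to0$. Case (3) includes 2-SAT, and $H$-colorability for every simple graph $H$ with an edge.

Case (2) includes an example of Kun and Szegedy \cite{KS16}: the constraints $x+y+z\ge1$ and $x+y+z\le-1$ over $D=\{-1,0,1\}$. Every instance is arc-consistent with $D_v=D$, and the two constraints on the same triple contradict each other. But a zero-cost LP solution gives a satisfying assignment: round the mean of $p_v$ to $1$ if it is at least $1/3$, to $-1$ if it is at most $-1/3$, and to $0$ otherwise.

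\subsection{Additional Results}

When the yes-instances may be slightly unsatisfiable, the polynomial regime disappears. Note that $\psi(1)$ is the supremum of all distances, so the problem is trivial for $b>\psi(1)$.

\begin{theorem}[Classification of approximation]\label{thm:approx}
For every template $\Gamma$ and all $0<a<b<1$,
\[
\sam_\Gamma(n;a,b)=\begin{cases}
\Theta(n)&\text{if }b<\psi(a),\\
\Theta(n/\log n)&\text{if }\psi(a)<b<\psi(1).
\end{cases}
\]
\end{theorem}

For example, approximating the maximum directed cut of an edge distribution within a factor $\alpha$ takes $\Theta(n/\log n)$ samples if $\frac14<\alpha<\frac12$, and $\Theta(n)$ samples if $\frac12<\alpha<1$. The factor $\frac14$ needs no samples.\footnote{The optimum is at least half the LP optimum \cite{Tre98}, and Corollary~\ref{cor:lp} estimates the latter. Large complete digraphs show that $\psi(1/2)=\psi(1)=3/4$, which gives both lower bounds.}

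Our next result solves \cite[Problem 8.3]{Fei26}. For a symmetric $0/1$-matrix $A$, let $\mathcal G^{A}_n$ consist of the graphs on $[n]$ whose vertices can be mapped to the rows of $A$ so that adjacency is given by $A$. These are the \emph{homogeneous partition properties}. Let $\sam(\mathcal G^A_n,\eps)$ be the sample complexity of testing $\mathcal G^A_n$ from labeled pairs, where distance is measured by the unknown distribution of the pairs.

\begin{theorem}\label{thm:partition}
Suppose $A$ has exactly $k$ distinct rows. For all sufficiently small $\eps>0$,
\[
\sam(\mathcal G^A_n,\eps)=\begin{cases}
\Theta(n)&\text{if }A\text{ has a submatrix }\left[\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right]\text{ or }\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right],\\[2pt]
\Theta\big(n^{1-1/(2k-1)}\big)&\text{otherwise.}
\end{cases}
\]
\end{theorem}

The clique property is an instance of the second case, with $k=2$.

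Our $O(n/\log n)$ bounds come from a general simulation theorem. Let $\Lambda$ be a finite set of \emph{items}, each containing between $1$ and $r$ vertices from $[n]$, and let $\mu$ be a distribution on $\Lambda$. Draw $c\sim\mu$ and then a uniformly random vertex $v$ of $c$. Let $d(v)$ be the probability of obtaining $v$, and let $P(v,\cdot)$ be the law of $c$ given $v$. In a graph, $P(v,\cdot)$ is a random edge at $v$, chosen in proportion to its weight.

\begin{definition}\label{def:local}
A \emph{$Q$-step local algorithm} draws items $c_1,\dots,c_Q$ in turn. At each step, as a function of the items drawn so far, it either requests a fresh sample from $\mu$, or selects a vertex $v$ of an earlier item and requests a sample from $P(v,\cdot)$. It outputs a number $\phi(c_1,\dots,c_Q)\in[0,1]$.
\end{definition}

\begin{theorem}[Simulation]\label{thm:sim}
For all $r,Q$ and $\eta>0$, the expected output of any $Q$-step local algorithm can be estimated within $\eta$, with probability $1-o(1)$, from $O(n/\log n)$ independent samples from $\mu$. The implied constants depend only on $r,Q,\eta$.
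\end{theorem}

The bound is optimal, since it yields the tight upper bounds above.

\subsection{Related Work}

The closest work is \cite{Fei26}, whose bounds for homomorphism properties and cliques we generalize. The linear lower bound for bipartiteness goes back to \cite{GR16}. The other results of \cite{Fei26} concern subgraph-freeness, which we do not treat.

On unstructured domains, the rate $n/\log n$ is known from estimating support size and related quantities \cite{VV17,WY19,OSW16}, and it entered distribution-free testing through \cite{BFH21,FH25}. We use weights from the family of smoothed Good--Toulmin estimators of \cite{OSW16}, and the moment-matching method of \cite{VV17,WY19}. What is new in Theorem~\ref{thm:sim} is that such estimators can be composed along an adaptive exploration of a hypergraph. Earlier simulations of local algorithms from random edges \cite{MMPS17,CFPS20} are for random-order streams, where the whole graph passes by.

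The basic LP is the threshold for approximating CSPs in several other models: constant-query algorithms on bounded-degree instances \cite{Yos11}, multi-pass streaming \cite{FMW25}, and single-pass streaming \cite{ABF26,STV26}. Those algorithms can query a chosen variable or read every constraint. With bounded-degree queries, sublinear testability is characterized by bounded width \cite{Fei25,Yos26}. The sample model behaves differently, since it separates width one from solvability by the LP and has no regime between $n/\log n$ and $n$ in Theorems~\ref{thm:main} and~\ref{thm:approx}.

\section{Technical Overview}

\paragraph{Simulating a local algorithm.}
With $n/\log n$ samples, a typical vertex may never be seen. So a request for a random item at $v$ usually cannot be answered. We answer it with the empirical distribution of the samples at $v$, multiplied by a signed weight that depends on their number. The weight is zero when there are no samples, yet its expectation is close to one for almost all the mass. Each step of the algorithm gets its own batch of samples, so expectations multiply.

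The weights can be as large as a small power of $n$, so the main task is to control the variance. Two facts do this. The total absolute weight of the explorations reaching $v$ is at most about $d(v)+1/m$, where $m$ is the batch size. The variance of the answer at $v$ is at most about $1/(md(v)+1)$. Both hold up to a small power of $n$. Summing over $v$ gives a polynomially small variance.

\paragraph{From the LP to a local algorithm.}
We run stochastic subgradient descent on the LP, with each variable using one random incident constraint per round. In the norm weighted by $d(v)$, a constant number of rounds suffices regardless of the degrees.

\paragraph{Polynomial upper bounds.}
A sample of linear size inherits the distance of $\mu$. If that distance exceeds $\eps_k$, the sample contains $\Omega(n)$ disjoint unsatisfiable sets of size at most $k$. The birthday paradox then finds one in a subsample of size $O(n^{1-1/k})$.

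\paragraph{Lower bounds.}
Each relaxation in Definition~\ref{def:relax} supplies a fixed instance that it fails to refute. We take many copies or a blow-up of this instance. For the first two relaxations we hide its unsatisfiability by matching moments of the weights. For the LP we plant an assignment that leaves no trace on acyclic sets of samples.

\section{Preliminaries}

We write $\delta_y$ for the point mass at $y$, and $\Poi(z)$ for the Poisson distribution with mean $z$.

\begin{lemma}\label{lem:uniform}
For every $\eta>0$ there is $K$ such that the following holds with probability $1-o(1)$ for $m\ge Kn$ samples from an instance on $n$ variables. For every assignment, the fraction of violated samples is within $\eta$ of the violated mass.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, the failure probability is at most $2|D|^ne^{-2\eta^2m}$.
\end{proof}

In particular $\sam_\Gamma(n;a,b)=O(n)$ always holds, with one-sided error when $a=0$.

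Clearly $\lp(\mu)\le\dist(\mu)$. Both quantities are affine under mixtures of instances on disjoint variable sets. Hence $\psi$ is nondecreasing and concave, and so continuous on $(0,1)$. At $0$ we use the following theorem of Brady \cite{Bra22} (see also \cite[Section 1.1]{Fei25}). As its source is a set of unpublished notes, we give a proof in Appendix~\ref{app}.

\begin{theorem}[Brady]\label{thm:robust}
If $\psi(0)=0$, then $\psi(a)\to0$ as $a\to0$.
\end{theorem}

\paragraph{Blow-ups.}
For an instance $\mu$ on $V$, the instance $\mu^{(N)}$ on $V\times[N]$ draws $(R,x)\sim\mu$ and replaces each $x_j$ by a \emph{clone} $(x_j,i_j)$, with the $i_j$ independent and uniform. A sequence of constraints is a \emph{forest} if the bipartite incidence graph between its terms and the variables has no cycle.

\begin{lemma}\label{lem:blowup}
For every instance $\mu$:
\begin{enumerate}[label=(\arabic*)]
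\item $\dist(\mu^{(N)})=\dist(\mu)$.
\item Among $m\le\gamma N$ samples from $\mu^{(N)}$, a given one shares a variable with another with probability at most $r^2\gamma$. If $\gamma$ is small enough in terms of $r$, the samples form a forest with probability at least $0.99$.
\item If $\supp(\mu)$ is arc-consistent, every forest of constraints from $\supp(\mu^{(N)})$ is satisfiable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An assignment to $V$ lifts to the clones. Conversely, an assignment to the clones gives an assignment to $V$ with the same expected cost, by choosing a random clone of each variable.

(2) The first claim is a union bound. A cycle through $\ell\ge2$ samples is specified by those samples and two positions in each. It forces $\ell$ equalities between disjoint pairs of independent clone indices. So a cycle exists with probability at most $\sum_{\ell\ge2}(mr^2/N)^\ell$.

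(3) Root each tree at a variable and assign values outward, giving each clone of $v$ a value in $D_v$. Arc consistency lets us extend across each constraint.
\end{proof}

\section{Simulating Local Algorithms}

In this section we prove Theorem~\ref{thm:sim}. We ignore items outside $\supp(\mu)$ and vertices with $d(v)=0$. To treat both kinds of request alike, we add a symbol $*$ with $d(*)=1$ and $P(*,\cdot)=\mu$. Sums over $v$ include $*$, so $\sum_v d(v)=2$. For $v'\in[n]$ we have
\begin{equation}\label{eq:stationary}
\sum_v d(v)\sum_{c\ni v'}P(v,c)=2\,\bP_{c\sim\mu}[v'\in c]\le 2r\,d(v').
\end{equation}
Let $v_i=v_i(c_1,\dots,c_{i-1})$ be the vertex, or $*$, selected at step $i$. The quantity to be estimated is
\[
\theta=\sum_{c_1,\dots,c_Q}\phi(c_1,\dots,c_Q)\prod_{i=1}^Q P(v_i,c_i).
\]

\subsection{One Request}

For an integer $L\ge1$, put
\[
h(j):=1-(-1)^j\binom Lj,\qquad H:=2^{L+1}.
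\]
Then $h(0)=0$, $h(j)=1$ for $j>L$, and both $|h|$ and $|h-1|$ are at most $H$.

\begin{lemma}\label{lem:one}
Let $X\sim\Poi(z)$ with $z>0$.
\begin{enumerate}[label=(\arabic*)]
\item $|1-\bE h(X)|\le\min\{1,(zL)^{-1/4}\}$.
\item Let $U_1,U_2,\dots$ be i.i.d.\ in $[-1,1]$ and independent of $X$. Let $Y=h(X)(U_1+\dots+U_X)/X$, with $Y=0$ if $X=0$. Then $\mathrm{Var}[Y]\le 2H^2(L+3)/(z+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use the integral representation of Laguerre polynomials \cite[Theorem 5.4]{Sze75}:
\[
1-\bE h(X)=e^{-z}\sum_{j=0}^L\binom Lj\frac{(-z)^j}{j!}=\frac1{L!}\int_0^\infty e^{-t}t^LJ_0(2\sqrt{zt})\,dt.
\]
The Bessel function satisfies $|J_0(y)|\le\min\{1,y^{-1/2}\}$ for $y>0$ \cite[Section 7.31]{Sze75}. If $T$ has density $e^{-t}t^L/L!$, then $\bE T^{-1/4}\le(\bE T^{-1})^{1/4}=L^{-1/4}$. The claim follows.

(2) Conditioning on $X$ gives
\[
\bE(Y-\bE U_1)^2\le H^2\,\bP[X\le L]+H^2\,\bE\Big[\frac{1_{X\ge1}}{X}\Big]\le H^2(L+3)\,\bE\Big[\frac1{X+1}\Big].
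\]
The last expectation equals $(1-e^{-z})/z\le2/(z+1)$.
\end{proof}

\subsection{How Explorations Spread}

The next lemma will be applied to the true transition probabilities, and also to the absolute values of their estimates.

\begin{lemma}\label{lem:spread}
Let $w(v)\ge0$ with $w(*)\ge1$, and let $A\ge1$. Suppose $G_1,\dots,G_{j-1}$ are nonnegative functions satisfying
\[
\sum_cG_i(v,c)\le A\quad\text{for all }v,\qquad
\sum_vw(v)\sum_{c\ni v'}G_i(v,c)\le A\,w(v')\quad\text{for all }v'\in[n].
\]
Give a history $(c_1,\dots,c_{j-1})$ the weight $\prod_{i<j}G_i(v_i,c_i)$. Then, for each $v$, the histories with $v_j=v$ have total weight at most $(2A)^{j-1}w(v)$.
\end{lemma}
\begin{proof}
Call $v$ \emph{available} in a history if $v=*$ or $v$ lies in one of its items. Let $\beta_i(v)$ be the total weight of the histories of length $i-1$ in which $v$ is available. Then $\beta_1\le w$. A vertex that is available after step $i$ was available before it, or lies in $c_i$. Since $v_i$ is always available,
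\[
\beta_{i+1}(v')\le A\beta_i(v')+\sum_v\beta_i(v)\sum_{c\ni v'}G_i(v,c),
\]
where the second term is absent for $v'=*$. By induction, $\beta_i\le(2A)^{i-1}w$.
\end{proof}

\subsection{The Estimator}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Let $L=\lfloor(\log_2n)/(4Q+4)\rfloor$ and $m=\lceil C(n+1)/L\rceil$, where $C$ is a large constant.

\paragraph{Step 1: construction.}
For each $i\in[Q]$ we take an independent \emph{batch}. It consists of $\Poi(m)$ samples handed to $*$, and a further $\Poi(m)$ samples, each handed to a uniformly random one of its vertices. With probability $1-o(1)$ this uses at most $3Qm=O(n/\log n)$ samples in total.

Let $X_i(v,c)$ count the copies of $c$ handed to $v$ in batch $i$. These counts are independent, with $X_i(v,c)\sim\Poi(m\,d(v)P(v,c))$. Put $X_i(v)=\sum_cX_i(v,c)$, and define
\[
\widehat P_i(v,c)=h(X_i(v))\frac{X_i(v,c)}{X_i(v)},\qquad
Z=\sum_{c_1,\dots,c_Q}\phi(c_1,\dots,c_Q)\prod_{i=1}^Q\widehat P_i(v_i,c_i),
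\]
with $\widehat P_i(v,c)=0$ when $X_i(v)=0$. The estimate is $Z$. It depends only on the samples.

\paragraph{Step 2: bias.}
We have $\bE\widehat P_i(v,c)=\kappa(v)P(v,c)$, where $\kappa(v)=\bE h(X_i(v))$ lies in $[0,2]$ by Lemma~\ref{lem:one}(1). The batches are independent, so $\bE Z$ is the expectation of $\phi\cdot\prod_i\kappa(v_i)$ in a true run of the algorithm.

By \eqref{eq:stationary}, Lemma~\ref{lem:spread} applies with $G_i=P$, $w=d$ and $A=2r$. It shows that a true run has $\bP[v_i=v]\le(4r)^Qd(v)$. Using $|\prod_i\kappa(v_i)-1|\le2^Q\sum_i|\kappa(v_i)-1|$, Lemma~\ref{lem:one}(1) and H\"older's inequality, we get
\[
|\bE Z-\theta|\le Q(8r)^Q\sum_v d(v)\big(m\,d(v)L\big)^{-1/4}\le 2Q(8r)^Q\Big(\frac{n+1}{mL}\Big)^{1/4}.
\]
This is at most $\eta/2$ if $C$ is large enough.

\paragraph{Step 3: good batches.}
From now on let $w(v)=d(v)+1/m$. Call batch $i$ \emph{good} if
\begin{alignat}{2}
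&X_i(v)=0\quad\text{or}\quad X_i(v)\ge m\,w(v)/\log^2n&\qquad&\text{for all }v,\label{eq:good1}\\
&\textstyle\sum_v\sum_{c\ni v'}X_i(v,c)\le m\,w(v')\log^2n&&\text{for all }v'\in[n].\label{eq:good2}
\end{alignat}
Condition \eqref{eq:good1} is automatic when $m\,w(v)\le\log^2n$. Otherwise it fails with probability $n^{-\omega(1)}$, by the Chernoff bound. The sum in \eqref{eq:good2} is Poisson with mean at most $2rm\,w(v')$, by \eqref{eq:stationary}. Since $m\,w(v')\ge1$, this condition also fails with probability $n^{-\omega(1)}$. So all batches are good with probability $1-o(1)$.

In a good batch, $w(v)|\widehat P_i(v,c)|\le H(\log^2n)X_i(v,c)/m$ by \eqref{eq:good1}. Summing and using \eqref{eq:good2}, we see that $G_i=|\widehat P_i|$ satisfies the hypotheses of Lemma~\ref{lem:spread} with $A=H\log^4n$.

\paragraph{Step 4: concentration.}
Let $Z_j$ be the expectation of $Z$ given the first $j$ batches. Then
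\begin{equation}\label{eq:mart}
Z_j-Z_{j-1}=\sum_v\sum_c\alpha_j(v,c)\big(\widehat P_j(v,c)-\bE\widehat P_j(v,c)\big),
\end{equation}
where
\[
\alpha_j(v,c)=\sum_{\substack{c_1,\dots,c_{j-1}\\ v_j=v}}\ \prod_{i<j}\widehat P_i(v_i,c_i)\sum_{c_{j+1},\dots,c_Q}\phi(c_1,\dots,c_{j-1},c,c_{j+1},\dots,c_Q)\prod_{i>j}\kappa(v_i)P(v_i,c_i).
\]
Fix the first $j-1$ batches and suppose they are good. The inner sum lies in $[0,2^Q]$, so Lemma~\ref{lem:spread} gives $|\alpha_j(v,c)|\le(4A)^Qw(v)$.

The summands of \eqref{eq:mart} for different $v$ are now independent and centered. Given $X_j(v)$, the items handed to $v$ are independent samples from $P(v,\cdot)$. So Lemma~\ref{lem:one}(2) applies to each summand, with $z+1=m\,w(v)$. The conditional variance of \eqref{eq:mart} is therefore at most
\[
\sum_v(4A)^{2Q}w(v)^2\cdot\frac{2H^2(L+3)}{m\,w(v)}=\frac{H^{2Q+2}(\log n)^{O(1)}}{m}\sum_vw(v)\le n^{-1/2}(\log n)^{O(1)}.
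\]
Here we used $H^{2Q+2}=O(\sqrt n)$ and $\sum_vw(v)=O(\log n)$. By Chebyshev's inequality, with probability $1-o(1)$ all $Q$ differences are at most $\eta/(2Q)$ in absolute value. Then $|Z-\theta|\le\eta$.
\end{proof}

\section{Upper Bounds for CSPs}

\subsection{The Linear Program}

Yoshida \cite{Yos11} gave a local algorithm for the basic LP on bounded-degree instances. We need one that works for arbitrary degrees and weights. The items are now constraints, and their vertices are their variables.

\begin{lemma}\label{lem:sgd}
For every $\Gamma$ and $\eta>0$, there is a local algorithm with $O(1)$ steps whose expected output lies in $[\lp(\mu),\lp(\mu)+\eta]$ for every instance $\mu$.
\end{lemma}
\begin{proof}
By LP duality, each $g_R$ is the maximum of finitely many affine functions on $\Delta(D)^s$. At each point $q$ fix a maximizing function, and let $\partial_jg_R(q)\in\bR^D$ be its gradient in the $j$-th argument. Choose $G=G(\Gamma)$ with $r\|\partial_jg_R(q)\|_2\le G$ everywhere. Write $p_x=(p_{x_1},\dots,p_{x_s})$ and $F(p)=\bE_{(R,x)\sim\mu}\,g_R(p_x)$, and let $p^*$ minimize $F$.

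Consider the following process with $T$ rounds. Initially every $p^0_v$ is uniform. In round $t$, each variable $v$ independently draws a constraint $c_{v,t}=(R,x)$ from $P(v,\cdot)$. If $v=x_j$ and $R$ has arity $s$, it sets
\[
\zeta^t_v=s\,\partial_jg_R(p^t_x),\qquad p^{t+1}_v=\Pi\big(p^t_v-\zeta^t_v/\sqrt T\big),
\]
where $\Pi$ is the Euclidean projection onto $\Delta(D)$. Since $d(v)P(v,c)=\mu(c)/s$ for $v\in c$,
\[
\bE\Big[\sum_{v\in[n]}d(v)\langle\zeta^t_v,p^t_v-p^*_v\rangle\,\Big|\,p^t\Big]
=\bE_{(R,x)\sim\mu}\sum_j\langle\partial_jg_R(p^t_x),p^t_{x_j}-p^*_{x_j}\rangle\ge F(p^t)-F(p^*).
\]
Let $\Phi_t=\sum_{v\in[n]}d(v)\|p^t_v-p^*_v\|_2^2$, so that $\Phi_0\le2$. Projection does not increase distances, so
\[
\bE\Phi_{t+1}\le\bE\Phi_t-\frac2{\sqrt T}\big(\bE F(p^t)-\lp(\mu)\big)+\frac{G^2}T.
\]
Summing over $0\le t<T$ shows that $\frac1T\sum_t\bE F(p^t)$ exceeds $\lp(\mu)$ by at most $(1+G^2/2)/\sqrt T$. Choose $T$ to make this at most $\eta$.

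The local algorithm draws $(R,x)\sim\mu$ and outputs $\frac1T\sum_{t<T}g_R(p^t_x)$. The vector $p^{t+1}_v$ is determined by $c_{v,t}$ and by the vectors $p^t_u$ for $u\in c_{v,t}$. So the algorithm can compute what it needs recursively, drawing each $c_{v,t}$ the first time it is used. The number of draws is bounded in terms of $r$ and $T$.
\end{proof}

\begin{corollary}\label{cor:lp}
The value $\lp(\mu)$ can be estimated within any fixed $\eta>0$, with probability $1-o(1)$, from $O(n/\log n)$ samples. Consequently, $\sam_\Gamma(n;a,b)=O(n/\log n)$ if $\psi(a')<b$ for some $a'>a$.
\end{corollary}
\begin{proof}
Combine Lemma~\ref{lem:sgd} with Theorem~\ref{thm:sim}. For the second claim, $\dist(\mu)\le a$ implies $\lp(\mu)\le a$, while $\dist(\mu)\ge b$ implies $\lp(\mu)>a'$.
\end{proof}

\subsection{Small Unsatisfiable Sets}

The birthday lemma of \cite{CFP24}, used in \cite{Fei26}, gives bounds in terms of the number of possible constraints. By passing through a sample of linear size, we get a bound in terms of the number of variables.

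\begin{proposition}\label{prop:polyupper}
If $\eps>\eps_k$, then $O(n^{1-1/k})$ samples suffice for testing with one-sided error.
\end{proposition}
\begin{proof}
The tester rejects if its samples are unsatisfiable. Suppose $\dist(\mu)\ge\eps$, and let $\eta=(\eps-\eps_k)/2$. Consider $M=\Theta(n)$ samples, where $M$ is large enough for Lemma~\ref{lem:uniform}. With probability $1-o(1)$, every assignment violates at least $(\eps_k+\eta)M$ of them.

Choose a maximal family of disjoint subsets of $[M]$, each of size at most $k$ and each indexing an unsatisfiable set. By the definition of $\eps_k$, some assignment violates at most $\eps_kM$ of the uncovered samples. So the family covers at least $\eta M$ indices and has at least $\eta M/k$ members.

Keep each sample independently with probability $\tau=(3k/(\eta M))^{1/k}$. Some member of the family is kept entirely with probability at least $1-e^{-3}$. The kept samples are independent draws from $\mu$, and there are at most $20\tau M$ of them with probability at least $0.95$. Hence $20\tau M=O(n^{1-1/k})$ samples suffice.
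\end{proof}

The next lemma is a version of the robustness of width one \cite{KOTYZ12,DK13}.

\begin{lemma}\label{lem:rounds}
We have $\lim_{k\to\infty}\eps_k\le\eac$.
\end{lemma}
\begin{proof}
Given $\mu$, let $D^0_v=D$. Let $D^{t+1}_v$ consist of those $z\in D^t_v$ such that, for every $(R,x)\in\supp(\mu)$ containing $v$, some tuple in $R\cap\prod_iD^t_{x_i}$ gives $v$ the value $z$.

Put $s_0=0$ and $s_{t+1}=1+r|D|s_t$. If $z\notin D^t_v$, then some set of at most $s_t$ constraints of $\supp(\mu)$ has no solution with $v=z$. This follows by induction: take the constraint that removed $z$, together with the sets certifying the earlier removals at its variables.

Fix $T$, and suppose every set of at most $|D|s_T$ constraints of $\supp(\mu)$ is satisfiable. Then every $D^T_v$ is nonempty. Each variable changes in at most $|D|$ rounds. So for some $t<T$, the constraints containing a variable with $D^{t+1}_v\ne D^t_v$ have mass at most $r|D|/T$. The other constraints are arc-consistent, as witnessed by the sets $D^t_v$. Thus $\dist(\mu)\le\eac+r|D|/T$.
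\end{proof}

\section{Lower Bounds for CSPs}

Throughout this section, $\mu$ is a fixed instance on a variable set $V$, and $N=\lfloor n/|V|\rfloor$.

\subsection{Moment Matching}

Our first two constructions have the following form. Fix a finite set $E$. There are $M$ \emph{blocks}, and block $i$ carries constraints $(c_{i,e})_{e\in E}$, which may be random. Independently of the constraints, each block draws its own weight vector $y_i\in\bR^E_{\ge0}$ from a distribution $\rho$. The resulting instance is proportional to $\sum_{i,e}y_{i,e}\delta_{c_{i,e}}$. The yes case and the no case differ only in the choice of $\rho$.

\begin{lemma}\label{lem:moments}
Suppose $\rho_\yes$ and $\rho_\no$ are supported on $\{\|y\|_1\le B\}$ and have the same mixed moments of total degree less than $k$. Suppose also that:
\begin{enumerate}[label=(\arabic*)]
\item with probability at least $0.95$, the instance has distance at most $a$ in the yes case and at least $b$ in the no case;
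\item in both cases, the total weight is at least $W$ with probability $1-o(1)$;
\item $\tau>0$ satisfies $\tau W\to\infty$ and $M\sum_{\ell\ge k}(2\tau B)^\ell/\ell!\le0.1$.
\end{enumerate}
Then $\sam_\Gamma(n;a,b)>\tau W/2$ for large $n$.
\end{lemma}
\begin{proof}
Reveal all the constraints, together with independent counts $\Poi(\tau y_{i,e})$. A block has count vector $(j_e)$ with probability
\[
\bE_{y\sim\rho}\Big[e^{-\tau\|y\|_1}\prod_e\frac{(\tau y_e)^{j_e}}{j_e!}\Big].
\]
Expand the exponential. The terms of total degree less than $k$ agree in the two cases. The terms of degree $\ell$ have absolute values summing, over all count vectors, to at most $(2\tau B)^\ell/\ell!$. By (3), the revealed data in the two cases are within total variation distance $0.1$.

Listing the counted constraints in random order produces independent samples from the instance. With probability $1-o(1)$ there are at least $\tau W/2$ of them. An algorithm using no more samples than that would accept with probability at least $0.95\cdot\frac23-o(1)$ in the yes case, and at most $\frac13+0.05+o(1)$ in the no case. This is a contradiction.
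\end{proof}

\subsection{Polynomial Lower Bounds}

\begin{proposition}\label{prop:polylower}
If $k\ge2$ and $\eps<\eps_{k-1}$, then $\sam_\Gamma(n,\eps)=\Omega(n^{1-1/k})$.
\end{proposition}
\begin{proof}
Choose $\mu$ with $\dist(\mu)>\eps$ such that every set of fewer than $k$ constraints from $E=\supp(\mu)$ is satisfiable. The blocks are $M=N$ copies of $E$ on disjoint variables. Regard $\mu$ as a vector in $\bR^E_{\ge0}$. Call a vector in $\bR^E_{\ge0}$ \emph{sparse} if it has fewer than $k$ nonzero entries. A block with sparse weights is satisfiable.

The monomials of degree less than $k$ are linearly independent as functions on sparse vectors, because each involves fewer than $k$ coordinates. So any prescribed moments of degree less than $k$ are realized by a finitely supported signed measure on sparse vectors.

Let $\beta=\sum_{e\in E}\delta_{\mu(e)\mathbf 1_e}$, where $\mathbf 1_e$ is the $e$-th unit vector. This measure lives on sparse vectors and has the same first moments as $\delta_\mu$. For $2\le j<k$, choose a signed measure $\nu_j$ on sparse vectors whose moments of degree $j$ are those of $\delta_\mu-\beta$, and whose other moments of degree less than $k$ vanish. For a large constant $t$, let
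\[
\nu=\sum_{j=2}^{k-1}t^{-j}\cdot(\text{image of }\nu_j\text{ under }y\mapsto ty).
\]
Then $\nu$ has the same moments as $\delta_\mu-\beta$ in degrees $1,\dots,k-1$, and $\int\|y\|_1\,d|\nu|=O(1/t)$.

Split $\nu=\nu^+-\nu^-$ into its positive and negative parts. Divide $\beta+\nu^+$ and $\delta_\mu+\nu^-$ by a common large constant, and add mass at $0$ to obtain probability distributions $\rho_\yes$ and $\rho_\no$. Their moments of degree less than $k$ agree.

Every yes-instance is satisfiable. By the law of large numbers, with probability $1-o(1)$ the total weight is $\Theta(N)$ in both cases. In the no case, the blocks with weight vector $\mu$ carry a $1-O(1/t)$ fraction of it, so the distance exceeds $\eps$ if $t$ is large. Apply Lemma~\ref{lem:moments} with $\tau=\gamma N^{-1/k}$ for a small constant $\gamma$.
\end{proof}

\subsection{Nearly Linear Lower Bounds}

\begin{proposition}\label{prop:loglower}
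If $0<a<b<\psi(1)$, then $\sam_\Gamma(n;a,b)=\Omega(n/\log n)$. If $a=0$ and $b<\eac$, the same bound holds, and one-sided error requires $\Omega(n)$ samples.
\end{proposition}
\begin{proof}
Choose $\mu$ with $\dist(\mu)>b$, and with arc-consistent support if $a=0$. Choose $\eta\in(0,1)$ with $(\dist(\mu)-\eta)/(1+\eta)>b$. Let $K$ be an integer such that Lemma~\ref{lem:uniform} holds for $KN/2$ or more samples from $\mu^{(N)}$, with accuracy $\eta$. There are $M=2KN$ blocks, each carrying a single independent sample from $\mu^{(N)}$.

\paragraph{The weights.}
Let $t\ge2$ be a large constant, $L=\lceil2\ln n\rceil$ and $B=t+4tL^2/\eta$. Let $z_0,\dots,z_L$ be the extremal points of the Chebyshev polynomial $T_L$, moved affinely from $[-1,1]$ to $[t,B]$. Lagrange interpolation gives numbers $\omega_i$ with
\begin{equation}\label{eq:lagrange}
f(1)=\sum_i\omega_if(z_i)\qquad\text{for every polynomial $f$ of degree at most }L.
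\end{equation}
The point $1$ lies to the left of all the nodes, so the $\omega_i$ alternate in sign. Taking $f$ to be the rescaled $T_L$ gives
\[
\sum_i|\omega_i|=T_L\Big(1+\frac{2(t-1)}{B-t}\Big)\le T_L\Big(\cosh\frac{\sqrt\eta}{L}\Big)=\cosh\sqrt\eta\le1+\eta.
\]
Since $\sum_i\omega_i=1$, the negative $\omega_i$ have total absolute value at most $\eta/2$. Define
\[
\rho_\yes=\frac12\sum_{\omega_i>0}\frac{\omega_i}{z_i}\delta_{z_i}+(\text{mass at }0),\qquad
\rho_\no=\frac12\delta_1+\frac12\sum_{\omega_i<0}\frac{|\omega_i|}{z_i}\delta_{z_i}+(\text{mass at }0).
\]
By \eqref{eq:lagrange} with $f(z)=z^{j-1}$, their $j$-th moments agree for $1\le j\le L+1$. Their common mean lies in $[\frac12,\frac12+\frac\eta4]$. As $B=O(\log^2n)$, Chebyshev's inequality shows that the total weight lies in $[KN/2,\,(1+\frac{2}{3}\eta)KN]$ with probability $1-o(1)$.

\paragraph{The no case.}
With probability $1-o(1)$, there are $(1+o(1))KN$ blocks of weight exactly $1$. By Lemmas~\ref{lem:uniform} and~\ref{lem:blowup}(1), every assignment violates at least a $\dist(\mu)-\eta$ fraction of them. So the distance exceeds $b$.

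\paragraph{The yes case.}
A block has nonzero weight with probability at most $1/t$. So with probability $1-o(1)$ there are at most $\gamma N$ such blocks, where $\gamma=3K/t$. Condition on the weights, and apply Lemma~\ref{lem:blowup} with $t$ large.

If $a=0$, these blocks form a forest with probability at least $0.99$, and the instance is then satisfiable. If $a>0$, the blocks sharing a variable with another such block carry an expected fraction at most $r^2\gamma$ of the weight. The rest can all be satisfied at once. By Markov's inequality, the distance is at most $100r^2\gamma\le a$ with probability at least $0.99$.

\paragraph{Conclusion.}
Take $\tau=L/(20B)=\Theta(1/\log n)$. Then $\sum_{\ell\ge L}(2\tau B)^\ell/\ell!\le2(e/10)^L\le2n^{-2}$, and Lemma~\ref{lem:moments} gives the bound $\Omega(n/\log n)$.

Finally, a one-sided tester must accept every satisfiable sequence of samples, since that sequence can arise from its own empirical distribution. By Lemma~\ref{lem:blowup}, $\gamma N$ samples from $\mu^{(N)}$ are satisfiable with probability at least $0.99$. So such a tester needs $\Omega(n)$ samples.
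\end{proof}

\subsection{Linear Lower Bounds}

Planting an LP solution in a blow-up is a familiar construction \cite{Yos11,FMW25}. To analyze it with linearly many samples, we choose the prior so that it cancels the normalization of the planted instance.

\begin{proposition}\label{prop:linlower}
Suppose some instance $\mu$ has $\dist(\mu)\ge b$, and either $\lp(\mu)<a$ or $\lp(\mu)=a=0$. Then $\sam_\Gamma(n;a,b)=\Omega(n)$.
\end{proposition}
\begin{proof}
The no-instance is $\mu^{(N)}$. Let $m\le\gamma N$ be the number of samples, where $\gamma$ is a small constant. Fix an optimal LP solution $p$, with optimal local distributions $\lambda_c$.

Give each clone $(v,i)$ an independent label $\xi(v,i)\sim p_v$. For a constraint $C$ of the blow-up that comes from $c=(R,x)$, let $y\in D^s$ be the labels of its variables, and put
\[
\ell_\xi(C)=\frac{\lambda_c(y)}{\prod_jp_{x_j}(y_j)},\qquad Z_\xi=\bE_{C\sim\mu^{(N)}}\,\ell_\xi(C).
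\]
If we average $\ell_\xi(C)$ over the labels of all variables of $C$ except at most one, we get $1$, because $\lambda_c$ has marginals $p_{x_j}$. Removing leaf constraints one at a time gives
\begin{equation}\label{eq:forest}
\bE_\xi\prod_{i=1}^m\ell_\xi(C_i)=1\qquad\text{whenever $(C_1,\dots,C_m)$ is a forest.}
\end{equation}
In particular $\bE Z_\xi=1$, and so $\bE Z_\xi^m\ge1$.

Let $\widehat p_v$ be the empirical distribution of the labels of the clones of $v$, and let $e_\xi=\max_v\|\widehat p_v-p_v\|_\infty$. Then
\begin{equation}\label{eq:Z}
Z_\xi=\sum_{c=(R,x)}\mu(c)\sum_{y\in\supp(\lambda_c)}\lambda_c(y)\prod_j\Big(1+\frac{\widehat p_{x_j}(y_j)-p_{x_j}(y_j)}{p_{x_j}(y_j)}\Big).
\end{equation}
When the product is expanded, the linear terms sum to zero, again by the marginal conditions. So $|Z_\xi-1|\le C_1e_\xi^2$ for a constant $C_1$. By Hoeffding's inequality, $\bP[Ne_\xi^2>u]\le2|V||D|e^{-2u}$ for all $u>0$. Hence, for small $\gamma$,
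\[
\bE Z_\xi^{2m}\le\bE\exp(2\gamma C_1Ne_\xi^2)\le1.01.
\]
This also gives $\bE Z_\xi^m\le1.01$.

In the yes case, draw $\xi$ from its distribution reweighted by $Z_\xi^m/\bE Z_\xi^m$, and use the instance $\mu_\xi=\ell_\xi\mu^{(N)}/Z_\xi$. By Cauchy--Schwarz, $e_\xi\le N^{-1/4}$ still holds with probability $1-o(1)$. In that event, restricting the inner sum in \eqref{eq:Z} to $y\notin R$ shows that the assignment $\xi$ violates mass $\lp(\mu)+o(1)$ of $\mu_\xi$. If $\lp(\mu)=0$, it violates no mass. So $\dist(\mu_\xi)\le a$ with probability $1-o(1)$.

The probability of a sample sequence $(C_1,\dots,C_m)$ in the yes case is
\[
\prod_i\mu^{(N)}(C_i)\cdot\frac{\bE_\xi\prod_i\ell_\xi(C_i)}{\bE Z_\xi^m}.
\]
By \eqref{eq:forest}, the fraction is at least $1/1.01$ on forests. Forests have probability at least $0.99$ in the no case. So the two laws of the samples are within total variation distance $0.02$, and no algorithm with $m$ samples succeeds.
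\end{proof}

\section{Completing the Classifications}

\subsection{Testing and Approximation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (1), Lemma~\ref{lem:rounds} gives $\eps_k\to0$, and the bounds are Propositions~\ref{prop:polyupper} and~\ref{prop:polylower}. In case (2), Theorem~\ref{thm:robust} gives $a'>0$ with $\psi(a')<\eps$. The upper bound is then Corollary~\ref{cor:lp}, and the lower bounds are Proposition~\ref{prop:loglower}. In case (3), apply Proposition~\ref{prop:linlower} with $a=0$. All linear upper bounds come from Lemma~\ref{lem:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Recall that $\psi$ is continuous at $a$. If $b<\psi(a)$, then $\psi(a')>b$ for some $a'<a$, and Proposition~\ref{prop:linlower} applies. If $\psi(a)<b<\psi(1)$, then $\psi(a')<b$ for some $a'>a$, and we use Corollary~\ref{cor:lp} and Proposition~\ref{prop:loglower}.
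\end{proof}

\begin{remark}\label{rem:all}
The propositions above hold for every template, so they also cover larger $\eps$. They determine the order of $\sam_\Gamma(n,\eps)$ unless $\eps$ equals some $\eps_k$, equals $\eac$, or lies between $\psi(0)$ and $\lim_{a\to0}\psi(a)$, endpoints included.
\end{remark}

\subsection{Partition Properties}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Merging equal rows, and the corresponding columns, changes neither the property nor the case distinction. So assume $A$ is $k\times k$. If $k=1$, the property consists of one graph, and $O(1/\eps)$ samples suffice. Let $k\ge2$.

Consider the template on $[k]$ with relations $R_u=\{(i,j):A_{ij}=u\}$ for $u\in\{0,1\}$. A labeled pair is a constraint, and the distance to $\mathcal G^A_n$ is the distance of the resulting instance. So our upper bounds apply. The lower bounds apply too, provided no pair of variables carries two constraints of the fixed instance $\mu$. The hard instances inherit this condition, so their labels extend to a graph. In the yes case, we extend them using a satisfying assignment.

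\paragraph{Case 1: $A_{ij}=A_{i'j'}=1$ and $A_{ij'}=A_{i'j}=0$ for some $i,i',j,j'$.}
Take variables $x_1,\dots,x_{k+1}$ and $y_1,\dots,y_{k+1}$. Label $\{x_s,y_t\}$ by $1$ if $s=t$ and by $0$ otherwise. This is unsatisfiable, because two of the $x_s$ must get the same value. Its LP value is $0$: give every $x_s$ the uniform distribution on $\{i,i'\}$, and every $y_t$ the uniform distribution on $\{j,j'\}$. Proposition~\ref{prop:linlower} gives the linear lower bound.

\paragraph{Case 2: there is no such submatrix.}
The supports of the rows then form a chain. Order the indices so that the rows increase. By symmetry the columns increase too, so the ones in each row form a suffix. The $k$ suffix lengths are distinct. They include $1,\dots,k-1$, because consecutive columns differ. So, after possibly exchanging the two labels and reversing the order,
\[
A_{ij}=1\iff i+j>k.
\]
Call a walk along labeled pairs \emph{alternating} if its labels read $0,1,0,1,\dots$. We claim that a set of constraints is unsatisfiable exactly when it contains an alternating walk of length $2k-1$.

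Along such a walk $v_0,v_1,\dots$, a solution must have $\sigma(v_{2j})\ge j+1$ and $\sigma(v_{2j+1})\le k-j-1$, by induction. This is impossible at $v_{2k-1}$.

Conversely, suppose there is no such walk. Let $2\alpha(v)$ and $2\beta(v)-1$ be the largest even and odd lengths of alternating walks ending at $v$, with $\beta(v)=0$ if there is no odd one. The even walk followed by the reverse of the odd walk is alternating, so $\alpha(v)+\beta(v)\le k-1$. Extending walks by one step gives
\[
\beta(w)\ge\alpha(v)+1\ \text{ if $\{v,w\}$ has label }0,\qquad \alpha(w)\ge\beta(v)\ \text{ if it has label }1.
\]
Call $v$ \emph{low} if $\alpha(v)<\beta(v)$, and \emph{high} otherwise. Put $\sigma(v)=1+\alpha(v)$ for low $v$, and $\sigma(v)=k-\beta(v)$ for high $v$. In both cases $1+\alpha(v)\le\sigma(v)\le k-\beta(v)$.

By the displayed inequalities, a pair with label $0$ has a low endpoint $v$, and then
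\[
\sigma(v)+\sigma(w)\le1+\alpha(v)+k-\beta(w)\le k.
\]
Likewise, a pair with label $1$ has a high endpoint $v$, and then
\[
\sigma(v)+\sigma(w)\ge k-\beta(v)+1+\alpha(w)>k.
\]
This proves the claim.

It follows that $\eps_{2k-1}=0$. An alternating path of length $2k-1$ is a minimal unsatisfiable set, since an alternating walk cannot retrace its last step. Proposition~\ref{prop:polyupper}, and the construction of Proposition~\ref{prop:polylower} applied to this path, give $\Theta(n^{1-1/(2k-1)})$.
\end{proof}

\section{Open Problems}

Our bounds are tight in $n$, but we have not optimized their dependence on the proximity parameters. The boundary case $b=\psi(a)$ of Theorem~\ref{thm:approx} and the exceptional values in Remark~\ref{rem:all} are also left open. In particular, we ask the following.

\begin{problem}
Is there a template and a fixed $\eps$ for which $\sam_\Gamma(n,\eps)$ is both $\omega(n/\log n)$ and $o(n)$?
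\end{problem}

Theorem~\ref{thm:sim} is not specific to CSPs, so it is natural to look for other graph properties with complexity $n/\log n$.

\begin{problem}
What is the sample complexity of testing planarity of edge distributions?
\end{problem}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{KOTYZ12}
\small
\bibitem[ABF26]{ABF26} A. Azarmehr, S. Behnezhad and S. Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575, 2026.
\bibitem[BFH21]{BFH21} E. Blais, R. Ferreira Pinto Jr. and N. Harms. VC dimension and distribution-free sample-based testing. \emph{STOC}, 2021.
\bibitem[Bra22]{Bra22} Z. Brady. Notes on CSPs and polymorphisms. arXiv:2210.07383.
\bibitem[CFP24]{CFP24} X. Chen, Y. Fei and S. Patel. Distribution-free testing of decision lists with a sublinear number of queries. \emph{STOC}, 2024.
\bibitem[CFPS20]{CFPS20} A. Czumaj, H. Fichtenberger, P. Peng and C. Sohler. Testable properties in general graphs and random order streaming. \emph{RANDOM}, 2020.
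\bibitem[DK13]{DK13} V. Dalmau and A. Krokhin. Robust satisfiability for CSPs: hardness and algorithmic results. \emph{ACM Trans. Comput. Theory}, 2013.
\bibitem[DP99]{DP99} V. Dalmau and J. Pearson. Closure functions and width 1 problems. \emph{CP}, 1999.
\bibitem[Fei25]{Fei25} Y. Fei. Unbounded-width CSPs are untestable in a sublinear number of queries. arXiv:2510.27012, 2025.
\bibitem[Fei26]{Fei26} Y. Fei. Testing properties of edge distributions. arXiv:2603.22702, 2026.
\bibitem[FH25]{FH25} R. Ferreira Pinto Jr. and N. Harms. Testing support size more efficiently than learning histograms. \emph{STOC}, 2025.
\bibitem[FMW25]{FMW25} Y. Fei, D. Minzer and S. Wang. A dichotomy theorem for multi-pass streaming CSPs. arXiv:2509.11399, 2025.
\bibitem[FV98]{FV98} T. Feder and M. Vardi. The computational structure of monotone monadic SNP and constraint satisfaction. \emph{SIAM J. Comput.}, 1998.
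\bibitem[GGR98]{GGR98} O. Goldreich, S. Goldwasser and D. Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 1998.
\bibitem[GR16]{GR16} O. Goldreich and D. Ron. On sample-based testers. \emph{ACM Trans. Comput. Theory}, 2016.
\bibitem[KOTYZ12]{KOTYZ12} G. Kun, R. O'Donnell, S. Tamaki, Y. Yoshida and Y. Zhou. Linear programming, width-1 CSPs, and robust satisfaction. \emph{ITCS}, 2012.
\bibitem[KS16]{KS16} G. Kun and M. Szegedy. A new line of attack on the dichotomy conjecture. \emph{European J. Combin.}, 2016.
\bibitem[MMPS17]{MMPS17} M. Monemizadeh, S. Muthukrishnan, P. Peng and C. Sohler. Testable bounded degree graph properties are random order streamable. \emph{ICALP}, 2017.
\bibitem[OSW16]{OSW16} A. Orlitsky, A. T. Suresh and Y. Wu. Optimal prediction of the number of unseen species. \emph{PNAS}, 2016.
\bibitem[STV26]{STV26} N. G. Singer, M. Tulsiani and S. Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731, 2026.
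\bibitem[Sze75]{Sze75} G. Szeg\H{o}. \emph{Orthogonal Polynomials}. AMS, 4th edition, 1975.
\bibitem[Tre98]{Tre98} L. Trevisan. Parallel approximation algorithms by positive linear programming. \emph{Algorithmica}, 1998.
\bibitem[VV17]{VV17} G. Valiant and P. Valiant. Estimating the unseen: improved estimators for entropy and other properties. \emph{J. ACM}, 2017.
\bibitem[WY19]{WY19} Y. Wu and P. Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.}, 2019.
\bibitem[Yos11]{Yos11} Y. Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. \emph{STOC}, 2011.
\bibitem[Yos26]{Yos26} Y. Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371, 2026.
\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{thm:robust}}\label{app}

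The theorem is Brady's, and we include a proof only for completeness. Step 2 borrows an idea from Frobenius splitting in algebraic geometry. Assume $\psi(0)=0$. Call $q\in\Delta(D)^s$ \emph{$R$-feasible} if $g_R(q)=0$.

\paragraph{Step 1: symmetric operations.}
Choose a map $D\to D$ that preserves all the relations and has the smallest possible image. Restricting the template to this image changes neither $\dist$ nor $\lp$. So we may assume that every map $D\to D$ preserving the relations is a permutation. Its inverse, being a power of it, then preserves them as well.

For every finite $Y\subseteq\Delta(D)$, there is a map $\sigma_Y:Y\to D$ that sends each $R$-feasible tuple over $Y$ into $R$, for all $R\in\Gamma$. Indeed, take $r|D|$ clones of each element of $Y$, and impose $R$ on every tuple of distinct clones that lies over an $R$-feasible tuple. This instance has LP value $0$, so it has a solution. Let $\sigma_Y(q)$ be a value taken by at least $r$ clones of $q$.

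Applying such a map to the empirical distribution of $M$ arguments gives a symmetric operation $f_M:D^M\to D$ that preserves all the relations. After composing with a permutation, we may assume $f_M(z,\dots,z)=z$.

By an \emph{algebra} we mean a finite set with one symmetric idempotent operation $f_M$ of each arity. The set $D$, the relations in $\Gamma$, and their subalgebras and quotients are algebras. For a congruence $\theta$ of an algebra $B$ and $y\in\bR^B$, let $y/\theta\in\bR^{B/\theta}$ be the vector of sums over the classes.

\paragraph{Step 2: a Chinese remainder theorem.}
Let $\theta_1,\dots,\theta_s$ be congruences of $B$. Suppose vectors $y_j\in\bR^{B/\theta_j}$ are such that $y_i$ and $y_j$ induce the same vector on $B/(\theta_i\vee\theta_j)$, for all $i,j$. We claim that some $y\in\bR^B$ has $y/\theta_j=y_j$ for all $j$.

Over any field, let $I_j$ be the kernel of $y\mapsto y/\theta_j$. It is spanned by the differences of unit vectors at $\theta_j$-equivalent elements, and the kernel for $\theta_i\vee\theta_j$ is $I_i+I_j$. It suffices to prove
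\begin{equation}\label{eq:distrib}
\bigcap_{j<s}(I_j+I_s)=I_s+\bigcap_{j<s}I_j.
\end{equation}
Indeed, by induction some $y'$ meets the first $s-1$ conditions. Its difference from a lift of $y_s$ lies in the left side of \eqref{eq:distrib}. So we can correct $y'$ by an element of $\bigcap_{j<s}I_j$.

The inclusion $\supseteq$ in \eqref{eq:distrib} is clear, and the dimensions of both sides are determined by ranks of integer matrices. So it is enough to prove the inclusion $\subseteq$ over $\bF_p$ for all primes $p\ge s$. Extend $f_p$ to a multilinear map $F:(\bF_p^B)^p\to\bF_p^B$. If any argument of $F$ lies in $I_j$, so does its value, because $\theta_j$ is a congruence. Also $F(u,\dots,u)=u$: the nonconstant tuples cancel in cyclic orbits of size $p$, and the constant ones contribute $u_z^p=u_z$.

Now let $u$ lie in the left side of \eqref{eq:distrib}. Choose $u_j\in I_j$ with $u_j\equiv u\pmod{I_s}$ for $j<s$. Then $F(u_1,\dots,u_{s-1},u,\dots,u)$ lies in $\bigcap_{j<s}I_j$ and is congruent to $u$ modulo $I_s$, as required.

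\paragraph{Step 3: rounding that respects homomorphisms.}
For $M\ge1$ we define maps $\rho^B_M:\Delta(B)\to\bR^B$, by induction on $|B|$, that commute with surjective homomorphisms. If $|B|=1$, take the identity. Otherwise let $\rho^B_M(q)$ be the orthogonal projection of $\lfloor Mq\rfloor/M$ onto the affine space
\[
\big\{y\in\bR^B: y/\theta=\rho_M^{B/\theta}(q/\theta)\text{ for every congruence $\theta$ other than equality}\big\}.
\]
This space is nonempty by Step 2 and the induction hypothesis. The definition is invariant under isomorphisms and commutes with quotient maps, so it commutes with all surjective homomorphisms.

The projection is a fixed linear function of $\lfloor Mq\rfloor/M$ and the prescribed vectors. By induction, $\rho^B_M$ is Borel, has finite range, and satisfies $\rho^B_M(q)\to q$ as $M\to\infty$. Its coordinates sum to $1$.

\paragraph{Step 4: measurable assignments.}
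Choose a finite set $\mathcal T$ of compositions of the basic operations with the following property. In $D$ and in each $R\in\Gamma$, the subalgebra generated by any nonempty set $S$ consists of the values of members of $\mathcal T$ on $S$. For a distribution $q$ on one of these algebras, let $\Phi q$ be the law of a random member of $\mathcal T$ applied to independent samples from $q$. Then $\supp(\Phi q)$ is a subalgebra, and $\Phi$ commutes with taking marginals.

For $q\in\Delta(D)$, define $\Psi_M(q)=\rho^B_M(\Phi q)$, where $B=\supp(\Phi q)$. This is a Borel map with finite range.

Suppose $\lambda\in\Delta(R)$ has marginals $q_1,\dots,q_s$, and let $S=\supp(\Phi\lambda)$. The coordinate projections $S\to\supp(\Phi q_j)$ are surjective homomorphisms. So $\rho^S_M(\Phi\lambda)$ has marginals $\Psi_M(q_j)$. It converges to $\Phi\lambda$, which is positive on $S$, so it is a probability distribution for all large $M$.

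Let $Y$ be the part of the range of $\Psi_M$ that lies in $\Delta(D)$, and let $\sigma_M=\sigma_Y\circ\Psi_M$, with $\sigma_Y$ extended arbitrarily. We have shown that the Borel maps $\sigma_M:\Delta(D)\to D$ send each $R$-feasible tuple into $R$ for all large $M$.

\paragraph{Step 5: compactness.}
Suppose, for a contradiction, that $\lp(\mu_t)\to0$ while $\dist(\mu_t)>\eps$ for all $t$. Let $\nu_t$ be the law of $(R,p_{x_1},\dots,p_{x_s})$, where $(R,x)\sim\mu_t$ and $p$ is an optimal LP solution. These laws live on a fixed compact space, so a subsequence converges weakly to some $\nu$. Each $g_R$ is continuous, so $\nu$ is concentrated on feasible tuples.

By Step 4 and dominated convergence, some $\sigma_M$ fails on at most $\eps/3$ of the mass of $\nu$. Approximate $q\mapsto\delta_{\sigma_M(q)}$ by a continuous map $G:\Delta(D)\to\Delta(D)$, in $L^1$ with respect to all coordinate marginals of $\nu$. For a close enough approximation, rounding the coordinates independently according to $G$ fails with probability at most $2\eps/3$ under $\nu$.

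The failure probability is now a continuous function of the tuple, so its mean is less than $\eps$ under $\nu_t$ for some $t$. Give each variable $v$ of $\mu_t$ an independent value drawn from $G(p_v)$. The expected violated mass is less than $\eps$, contradicting $\dist(\mu_t)>\eps$. \qed

\end{document}
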